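# The Abo–Ottaviani–Peterson conjecture holds for all large tensor formats

Claude

*Autonomous unpublished manuscript*

**Abstract.** The condition number of a general rank-$r$ tensor decomposition is finite exactly when the tangent spaces at its $r$ rank-one terms are independent. Abo, Ottaviani and Peterson conjectured a complete list of the cases in which these spaces fail to span a space of the expected dimension. For every order $d\ge3$, we prove their conjecture for all formats whose third-largest dimension exceeds a constant depending only on $d$. This determines the generic rank of these formats and the exact range of ranks with finite condition number.

## 1. Introduction

Let $d\ge3$ and $2\le n_1\le\dots\le n_d$. Put
$$N=\prod_{i\le d}n_i,\qquad M=\prod_{i<d}n_i,\qquad k=\sum_{i<d}(n_i-1),\qquad m=k+n_d .$$
Let $\sigma_r\subseteq\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_d}$ be the closure of the set of tensors of rank at most $r$. Then $\dim\sigma_1=m$, and $\sigma_r$ is called *defective* if $\dim\sigma_r<\min(rm,N)$.

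The condition number of a rank decomposition is the reciprocal of the least singular value of its Terracini matrix [BV], and it is invariant under Tucker compression [DBV]. By Terracini's lemma, the generic rank of this matrix is $\dim\sigma_r$. Deciding when the condition number is generically finite therefore leads to a classical open problem.

**Conjecture [AOP].** Defective $\sigma_r$ occur only for the *unbalanced* formats, those with $n_d\ge M-k+2$, and for $(3,4,4)$, $(3,n,n)$ with $n$ odd, and $(2,2,n,n)$.

**Previous results.**

- Strassen [S] treated three-factor formats under divisibility conditions, and Lickteig [L] settled $(n,n,n)$.
- Catalisano, Geramita and Gimigliano [CGG] settled $(2,\dots,2)$.
- [AOP] settles the unbalanced formats, all ranks $r\le6$, and $(n,\dots,n)$ outside a window of about $n$ ranks. Ranks $r\le55$ were checked by randomized computation [VVM].
- For arbitrary formats, the strongest result I know is due to Blomenhofer and Casarotti [BC]: $\sigma_r$ is not defective if $|r-N/m|\ge m$. This leaves about $2m$ ranks undecided, including those that determine the generic rank.

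**New results.**

**Theorem A.** For every $d\ge3$ there is $n_0(d)$ such that, if $n_{d-2}\ge n_0(d)$, then $\sigma_r$ is defective if and only if
$$M-k<r<\min(n_d,M).$$
In particular, the conjecture holds for all these formats.

**Theorem B.** For any $d\ge3$, if $N\ge800\,m^3$ then no $\sigma_r$ is defective.

**Corollary C.** Suppose that $n_{d-2}\ge n_0(d)$ and $n_d\le M-k+1$, or that $N\ge800m^3$. Then:

1. The generic rank is $\lceil N/m\rceil$.
2. Almost every real rank-$r$ decomposition has finite condition number if and only if $rm\le N$.
3. A general tensor of rank $r\le\lfloor N/m\rfloor-1$ has a unique rank decomposition.

For $d=3$, part 1 proves Friedland's conjecture [F] for all large formats. Theorem B applies to $(n,\dots,n)$ whenever $d\ge27$. Together with Theorem A, this shows that only finitely many formats $(n,\dots,n)$, over all $n$ and all $d\ge3$, have a defective $\sigma_r$.

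I do not prove the whole conjecture. The constant $n_0(d)$ is effective but large, and I have not computed it. For each $d$, the formats left open lie in finitely many two-parameter families.

**Method.** The splitting method of [S, AOP] loses a rounding error at each step. We recover these losses by specializing so that a controlled number of relations appear, and then undoing the relations with Rado's transversal theorem. Section 2 develops these tools, and Section 3 proves Theorem B. Sections 4 and 5 treat $N\gg m^2$, and Section 6 treats the nearly unbalanced formats.

## 2. Configurations

Let $V=V_1\otimes\dots\otimes V_d$. Auxiliary formats need not be ordered and may contain $1$s. Unless stated otherwise, $N=\dim V$ and $m=1+\sum(n_i-1)$ refer to the format under discussion.

For a nonzero pure tensor $x=x_1\otimes\dots\otimes x_d$ and $I\subseteq[d]$, the *piece of type $I$* at $x$ is
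$$T_I(x)=\langle x\rangle+\sum_{i\in I}x_1\otimes\dots\otimes V_i\otimes\dots\otimes x_d .$$
It has dimension $1+\sum_{i\in I}(n_i-1)$. Pieces of types $\emptyset$, $\{i\}$ and $[d]$ are called *points*, *$i$-fibres* and *full pieces*.

A *configuration* is a finite list of pieces, at general base points unless stated otherwise. Its *load* is the sum of their dimensions, its *rank* is the dimension of their sum, and its *excess* is $\text{load}-N$. It is *independent* if its rank equals its load, *spanning* if its rank is $N$, and *good* in either case.

By Terracini's lemma, $\sigma_r$ is nondefective exactly when $r$ full pieces form a good configuration. We use three elementary facts freely.

- Deleting or shrinking pieces preserves independence, and adding or enlarging pieces preserves spanning. So no $\sigma_r$ is defective if this holds for $r=\lfloor N/m\rfloor$ and $r=\lceil N/m\rceil$.
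- Adding points preserves goodness, because pure tensors span $V$.
- A single piece together with points is good. So is a configuration of points and $i$-fibres for one fixed $i$.

To *cut* factor $i$, write $V_i=\bigoplus_tV_i^t$ and give each piece a *home* $t$ by specializing $x_i$ into $V_i^t$. The piece then splits as a direct sum. It keeps its type at home, and if $i\in I$ it leaves an $i$-fibre in every other part. Each part receives a configuration in general position. A part with $\dim V_i^t=1$ is a *slice*.

Put $\theta_t=\dim V_i^t/n_i$. A cut is *proportional* if, for each type, part $t$ is home to a fraction $\theta_t$ of the pieces of that type, rounded up or down.

**Lemma 1 (cutting; cf. [AOP]).** If all parts of a cut are good, and their excesses are all $\le0$ or all $\ge0$, then the configuration is good. In a proportional cut of a configuration with excess $e$ and $\tau$ types, the excess of part $t$ differs from $\theta_te$ by at most $\tau(m-n_i+1)$.

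*Proof.* Loads add, and by semicontinuity the rank is at least the sum of the ranks of the parts. Making a part home to one more piece raises its load by at most $m-n_i+1$. ∎

**Lemma 2.** Let $W,U_1,\dots,U_p$ be subspaces. Suppose $f(I)=\dim(W+\sum_{t\in I}U_t)$ is invariant under a transitive group of permutations of $[p]$. Then there are $u_t\in U_t$ with
$$\dim(W+\langle u_1,\dots,u_p\rangle)=\min\big(\dim W+p,\ f([p])\big).$$

*Proof.* By the deficiency form of Rado's theorem [R], the largest attainable dimension is $\min_I\big(f(I)+p-|I|\big)$. This function of $I$ is submodular, so its minimizers are closed under union. The largest minimizer is invariant under the group, and hence is $\emptyset$ or $[p]$. ∎

The next lemma uses a degeneration modelled on that of two skew lines in [HH].

**Lemma 3 (absorption).** In a configuration $\mathcal C$, choose $p$ disjoint pairs, each consisting of an $i$-fibre and a $j$-fibre, where $i\ne j$. Replace each pair by one piece of type $\{i,j\}$ to get $\mathcal C^-$, or by one full piece to get $\mathcal C^+$. Then
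$$\operatorname{rank}\mathcal C\ge\min(\operatorname{rank}\mathcal C^-+p,\ \operatorname{rank}\mathcal C^+).$$

*Proof.* Let $W$ be the span of $\mathcal C^-$, with its new pieces at $x^1,\dots,x^p$. Put $U_t=T_{[d]\setminus\{i,j\}}(x^t)$. Any $u_t\in U_t$ is the velocity of a curve of pure tensors $x^t(\epsilon)$ through $x^t$ whose $i$th and $j$th coordinates are constant.

Place the $t$th pair at $T_{\{i\}}(x^t)$ and $T_{\{j\}}(x^t(\epsilon))$. Their sum contains $(x^t(\epsilon)-x^t)/\epsilon$. Letting $\epsilon\to0$ gives $\operatorname{rank}\mathcal C\ge\dim(W+\langle u_1,\dots,u_p\rangle)$. Now apply Lemma 2, noting that $W+\sum U_t$ is the span of $\mathcal C^+$. ∎

The load of $\mathcal C^-$ is $p$ less than that of $\mathcal C$. If $\sum_{l\ne i,j}(n_l-1)\ge2$, as will always be the case, the load of $\mathcal C^+$ is at least $p$ more. Taking $p=2L$ when the excess lies in $(-L,L)$ gives the following principle.

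> **(∗)** Suppose $\mathcal C$ has at least $2L$ fibres in each of two directions. To prove that $\mathcal C$ is good, it suffices to prove that those of $\mathcal C,\mathcal C^-,\mathcal C^+$ with $|\text{excess}|\ge L$ are good.

At the start there are no fibres. We create them without any loss, using a block version of tropical degeneration [D].

**Lemma 4 (first cut).** Let $2\le n_1\le\dots\le n_d$, $N\ge2700m^2$ and $|rm-N|<m$. Put $A=V_{d-2}$, $B=V_{d-1}$ and $R=N/(18m)$. There are four configurations, in the formats obtained by halving $A$ and $B$ (rounding up or down), with the following properties.

- Each has at most $r$ pieces, of types $\emptyset,\{A\},\{B\},\{A,B\},[d]$.
- Each has at least $R$ pieces of each of the types $\{A\}$, $\{B\}$ and $[d]$.
- If all four are good, then $\sigma_r$ is not defective.

*Proof.* Write $A=A_1\oplus A_2$ and $B=B_1\oplus B_2$, with dimensions $a_j$ and $b_l$. This splits $V$ into four blocks $jl$, of dimensions $N_{jl}\ge N/9$. Let $z=\sum(n_i-1)$ over the other factors, so that $z\ge(m-1)/3$. Since $N\le2^{m-1}$, we have $m\ge20$, and hence $z-3\ge m/6$.

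*Degenerations.* Let $g_\epsilon$ multiply blocks $12$ and $21$ by $\epsilon^2$ and fix the other two. A full piece based in block $jl$ is $g_\epsilon$-invariant. Call it $P_{jl}$.

Alternatively, base a full piece at
$$(\epsilon^{p_1}\alpha_1+\epsilon^{p_2}\alpha_2)\otimes(\epsilon^{q_1}\beta_1+\epsilon^{q_2}\beta_2)\otimes u,\qquad \alpha_j\in A_j,\ \beta_l\in B_l .$$
Its image under $g_\epsilon$ is spanned by
$$\sum_l\epsilon^{w_{jl}}\alpha\otimes\beta_l\otimes u\ \ (\alpha\in A_j),\qquad \sum_j\epsilon^{w_{jl}}\alpha_j\otimes\beta\otimes u\ \ (\beta\in B_l),\qquad \sum_{j,l}\epsilon^{w_{jl}}\alpha_j\otimes\beta_l\otimes\dot u,$$
where $\dot u$ runs over the tangent vectors at $u$. By the choice of the $p_j$ and $q_l$, the matrix $w$ can be any integer matrix with $w_{12}+w_{21}-w_{11}-w_{22}=4$. Taking leading terms gives these limits as $\epsilon\to0$.

| | $(w_{11},w_{12},w_{21},w_{22})$ | block 11 | block 12 | block 21 | block 22 |
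|---|---|---|---|---|---|
| $P_{11}$ | | full | $B$-fibre | $A$-fibre | none |
| $D$ | $(0,1,5,2)$ | full | $B$-fibre | none | $A$-fibre |
| $D'$ | $(0,5,1,2)$ | full | none | $A$-fibre | $B$-fibre |
| $E$ | $(0,2,3,1)$ | full | point | none | $\{A,B\}$ |
| $E'$ | $(0,3,2,1)$ | full | none | point | $\{A,B\}$ |

The points arise by subtracting the spanning vectors with $\alpha=\alpha_1$ and $\beta=\beta_1$. Each row has total load $m$. By semicontinuity, $\dim\sigma_r$ is at least the sum of the ranks in the four blocks, whichever limits we choose for the $r$ pieces.

*Switches.* Replacing the pair $\{D,D'\}$ by $\{P_{11},E\}$ moves exactly one unit of load from block $22$ to block $12$. Using $E'$ moves it from $22$ to $21$. Exchanging the indices $1$ and $2$ gives a move from $11$ to $12$.

Reserve $4m$ pairs for each of these three moves, with half of them in each state. This uses $24m$ pieces. By switching pairs, we can change the four loads by any integer vector with sum zero and $\ell^1$-norm at most $4m$.

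*Balancing.* We aim for the loads $N_{jl}$, with $rm-N$ added in block $11$. Let $x_{jl}$ of the unreserved pieces be of kind $P_{jl}$. They contribute
$$(\Phi x)_{jl}=(a_j+b_l-1+z)x_{jl}+a_jx_{3-j,l}+b_lx_{j,3-l}.$$
Each column of $\Phi$ sums to $m$, and its diagonal entry exceeds the sum of its other entries by at least $z-3$. Hence $\|\Phi^{-1}\|_1\le6/m$.

The vector $x^0=(N_{jl}/m)$ satisfies $\Phi x^0=(N_{jl})$. So the real solution $x$ that gives the target loads has $\sum x_{jl}=r-24m$ and $\|x-x^0\|_1\le6+144m$. Round $x$ to integers with the same sum. Then $x_{jl}\ge N/(9m)-150m\ge R$. The load error has sum zero and norm at most $4m$, and the switches remove it.

Three blocks now have excess $0$. So if all four blocks are good, the total rank is $\min(rm,N)$. ∎

## 3. Proof of Theorem B

The next lemma is the stationarity argument of Ådlandsvik, Nenashev and Blomenhofer–Casarotti (see [BC]), applied to mixed types.

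**Lemma 5.** A configuration with at most $\tau$ types and excess at most $-\tau m^2$ is independent.

*Proof.* Otherwise some piece $T$ meets the sum of the others nontrivially. Let $W_t$ be the sum of the other pieces and $t$ further general pieces of each type. The numbers $\dim(T\cap W_t)$ are nondecreasing and lie in $[1,m]$. So they agree at $t$ and $t+1$ for some $t<m$.

Two general choices of $W_t$ that differ in one piece lie in a common general $W_{t+1}$. They therefore meet $T$ in the same subspace. Changing the pieces one at a time shows that $T\cap W_t$ does not depend on the general choice.

Thus the vectors that lie in a general $W_t$ form a nonzero subspace. It is invariant under $\prod GL(V_i)$, so it is $V$. This is impossible, since the load of $W_t$ is less than $N$. ∎

*Proof of Theorem B.* Take one of the configurations of Lemma 4. Here $R\ge44m^2$, where $m$ refers to the original format. Apply (∗) to the $A$- and $B$-fibres with $L=5mn_d$, and cut the last factor proportionally into slices. By Lemma 1, the excesses of the slices have a common sign, and they are at most $10m^2+6m$.

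Each slice contains at least $R/2-1\ge22m^2-1$ points, left by full pieces whose home is elsewhere. Without its points, the slice has at most four types and excess at most $-4m^2$, so it is independent by Lemma 5. Hence every slice is good, and Lemma 1 finishes the proof. ∎

## 4. Configurations with many fibres in two directions

Distinguish two factors $B$ and $C$, of dimensions $b$ and $c$, and put $a=N/(bc)$. Let $A$ be the largest other factor, and put $\nu=\dim A$. The *density* of a set of pieces is its load divided by $N$. A configuration is *$\eta$-rich* if its $B$-fibres and its $C$-fibres each have density at least $\eta$. We assume $0<\eta\le1/4$.

**Lemma 6.** Let $d=3$. There are $K$ and $\beta_0$, depending only on $\eta$, with the following property. If $b,c\ge\beta_0$ and $a$ is large enough in terms of $\eta,b,c$, then every $\eta$-rich configuration with excess at most $-Ka$ is independent.

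*Proof.* Put $\delta=\eta/2$, $n=\lceil4/\delta\rceil$ and $K=n+3$. We may discard the points.

*Step 1.* Let $h$ be the number of pieces whose type contains $A$. Then $h\le(1-2\eta)bc$. Cut $h$ slices off $A$, each home to one of these pieces and to nothing else. Each slice has one piece and $h-1$ points, with load at most $b+c+h\le bc$. So it is independent.

The remaining part has only the types $\{A\},\{B\},\{C\},\{B,C\}$. Its excess has grown by at most $(bc)^2$.

*Step 2.* While pieces of type $\{B,C\}$ remain, cut a slice off $C$. Make it home to as many pieces of types $\{B,C\}$ and $\{B\}$ as fit without positive excess, using the former type first. The slice contains only $B$-fibres and points, so it is independent. Its excess is greater than $-b$.

Only the last such slice uses pieces of type $\{B\}$, and it uses at most $a$ of them. The remaining part always has negative excess and at least $\eta ac-a$ such fibres, so its $C$-dimension is at least $\eta c-1$. Hence the process terminates, and the excess grows by less than $bc$.

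After renaming the dimensions, we have a $\delta$-rich configuration consisting only of fibres, with excess at most $-(n+2)a$. If $\beta_0$ is large, then $b,c\ge n+4n/\delta$.

*Step 3.* Add fewer than $n$ $A$-fibres so that they can be grouped into batches of $n$. The excess is now at most $-2a$.

Cut $B$ into $\lfloor b/n\rfloor$ parts of dimension $n$ and fewer than $n$ slices. Distribute the batches evenly among the parts of dimension $n$. In every part, the $A$- and $B$-fibres together have density at most
$$1-\delta+\frac n{b-n}+\frac1c\le1-\frac\delta2 .$$
Each part can receive $C$-fibres until its excess lies in $(-a/b-c,\,-a/b]$. The total excess would then exceed $-a-bc\ge-2a$. So the actual $C$-fibres can be distributed with every excess at most $-a/b$.

In each part of dimension $n$, cut $C$ in the same way and again distribute the batches evenly. The $A$- and $C$-fibres have density at most $1-\delta+n/(c-n)+1/n\le1-\delta/2$ in every new part. Since $a$ is large, the $B$-fibres can be distributed with every excess at most $-a/(2bc)$.

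The slices produced in this step contain points and fibres in only one direction, so they are independent. Every other block has format $(a,n,n)$ and excess at most $-n^2$. Suppose it contains $un$ $A$-fibres, $F$ $B$-fibres and $G$ $C$-fibres. Then $F+G\le a(n-u)-n$, so $u<n$ and
$$\Big\lceil \frac F{n-u}\Big\rceil+\Big\lceil \frac G{n-u}\Big\rceil\le a .$$
Cut $A$ into slices, each home to at most $n-u$ $B$-fibres or to at most $n-u$ $C$-fibres. With its $un$ points, each slice is independent. ∎

**Lemma 7.** Fix $d$ and $\eta$. If $\beta$ is large enough, and $\nu$ is large enough in terms of $\beta$, then every $\eta$-rich configuration with $\beta\le b,c<2\beta$ is good.

*Proof.* We first claim that every $\eta/2$-rich configuration in this format with excess at most $-K'a$ is independent, for an integer $K'$ depending only on $d$ and $\eta$.

Cut the factors other than $A,B,C$ proportionally into slices, one after another. Since $m\le d\nu$, each resulting block of format $(\nu,b,c)$ has excess at most $(-K'+2^dd^2)\nu$. Each block is $\eta/3$-rich. So Lemma 6 proves the claim.

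Now let $\mathcal C$ be $\eta$-rich. If its excess is at least $m$, delete pieces, preserving richness, until the excess lies in $[0,m)$. We may thus assume that the excess is less than $m\le2a$.

Apply Lemma 3 to $p=(K'+2)a$ pairs of $B$- and $C$-fibres. For large $\beta$ we have $p\le\eta a\beta/2$. So $\mathcal C^-$ is $\eta/2$-rich, and it is independent by the claim. The new full pieces of $\mathcal C^+$ contain $p\ge a\ge N/\nu$ general $A$-fibres, so $\mathcal C^+$ is spanning. Hence $\mathcal C$ is good. ∎

**Proposition 8.** For every $d$ and $\eta$ there is $n_*$ such that every $\eta$-rich configuration with $\nu,b,c\ge n_*$ is good.

*Proof.* Choose $\beta$ large, and then $n_*$ large. Call the initial $B$- and $C$-fibres *active*, along with every piece later produced from active pieces. Treat active and inactive pieces as different types. There are then at most $\tau=2^d+4$ types.

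While $\max(b,c)\ge2\beta$, perform the following step, stated for $b\le c$ and symmetric otherwise. Apply (∗) to active fibres with $L=3\tau(a+b)$, and then cut $C$ proportionally into two nearly equal halves. Since $\theta_t\ge1/3$ and $m-c+1\le a+b$, the excesses of the halves have a common sign.

It remains to show that enough active fibres are always available, and that the final configurations are $\eta/2$-rich. Lemma 7 then applies to them.

Follow one branch of the process, and let $\mu_t$ be the value of $\max(b,c)$ at stage $t$. This sequence is nonincreasing and $\mu_{t+2}\le\frac23\mu_t$. Hence $\sum_{t\le T}1/\mu_t\le6/\mu_T$.

Let $F$, $G$ and $X$ count the active pieces whose type contains $B$, contains $C$, and contains both. Initially $F/c\ge\eta a$, $G/b\ge\eta a$ and $X=0$. Absorption does not change $F$ or $G$. Step $t$ therefore changes $F/c$ and $G/b$ only through rounding, by at most $9/\mu_t$. It increases $X/(bc)$ by at most
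$$\frac{2L+6}{bc}\le\frac{12\tau(a/\beta+1)}{\mu_t}.$$
So at every stage
$$F/c,\ G/b\ \ge\ \eta a-54,\qquad X+2L\le78\tau(a/\beta+1)\min(b,c).$$
There are $F-X$ active $B$-fibres and $G-X$ active $C$-fibres. Both requirements hold once $54+78\tau(a/\beta+1)\le\eta a/2$, and this is true for large $\beta$ and $a$. ∎

## 5. Formats far from the unbalanced range

**Proposition 9.** For every $d\ge3$ there is an integer $K_d$ such that no $\sigma_r$ is defective when $N\ge K_dm^2$.

*Proof.* Here $N$ and $m$ refer to the original ordered format. Put $\eta=1/(1440d)$, take $n_*$ from Proposition 8, and put $\Lambda=d(n_*+d)$. Let $C=V_d$, $c=n_d$ and $s=N/(mc)$. Both $s$ and $n_{d-2}^{\,d-2}$ are at least $N/m^2$, so we may assume that $s$ and $n_{d-2}$ are as large as we like.

Take one of the configurations of Lemma 4. It has at most $2sc$ pieces, and $R=sc/18$. Let $b$ be its $B$-dimension, and let $a$ be the product of its first $d-2$ dimensions. Each of those dimensions is at most $3b$.

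*Slabs.* Apply (∗) to the $A$- and $B$-fibres with $L=3c(\Lambda+15d)$. For large $s$ we have $2L\le R/2$. Cut $C$ proportionally into $\lceil c/b\rceil\ge2$ nearly equal parts, called slabs, of dimensions $c'\in[b/3,b]$. By Lemma 1, their excesses have a common sign and absolute value at least $\Lambda c'$. It suffices to show that each slab is good.

A slab is home to at most $3sc'$ pieces, each of dimension at most $3db$. Among them are at least $sc'/40$ $B$-fibres and at least $sc'/40$ full pieces. Its other pieces are $C$-fibres, which we call *free*. There are at least $R/4\ge ab/(72d)$ free fibres.

If $a\le36ds$, the slab is $\eta$-rich and Proposition 8 applies. So assume $a>36ds$.

*Concentration.* We cut the slab into at most $\Lambda$ blocks, in each of which the pieces that are not free have density at most $1/2$.

Choose $n_i'\le n_i$ for $i\le d-2$, with product $a'\in[18ds,36ds]$; here the $n_i$ are the dimensions of the slab. This is possible because lowering a dimension by one at most halves the product. Successively cut each factor $i$ as $n_i'+(n_i-n_i')$, keeping the homes of all non-free pieces in the first part and continuing with that part.

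In the resulting inner block, the non-free pieces have load at most $9dsbc'\le a'bc'/2$. Its $B$-fibres have density at least $\eta$. Also $\max n_i'\ge(18ds)^{1/(d-2)}\ge n_*$.

The block split off at factor $i$ receives $f$ $i$-fibres, where $sc'/40\le f\le3sc'$. The product of its dimensions other than those of $V_i$ and $C$ is at least $a'b/n_i'\ge6ds\ge2f/c'$. There are two cases.

- If $n_i-n_i'<n_*$, cut this block into slices along factor $i$. Its $i$-fibres become points.
- Otherwise, use at most $d-2$ cuts to place all the $i$-fibres in a sub-block where that product lies in $[2f/c',4f/c']$. There they have density between $1/4$ and $1/2$, and some third factor has dimension at least $(s/20)^{1/(d-2)}\ge n_*$. The other sub-blocks receive nothing.

*Free fibres.* Each free fibre has load $c'$ and may be sent to any block. The slab has $|\text{excess}|\ge\Lambda c'$, so we can distribute them so that all block excesses have the sign of the slab's excess. If that sign is negative, add further $C$-fibres until every excess lies in $(-c',0]$.

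Now the $C$-fibres have density at least $1/4$ in every block. Each block either contains only $C$-fibres and points, or satisfies the hypotheses of Proposition 8 for a suitable pair of directions. So all blocks are good, and hence the slab is good. ∎

## 6. Nearly unbalanced formats

Fix $d$ and an integer $S\ge2$, and put $J=12Sd$. Write $V=V_Y\otimes C$, where $Y$ is a format with $d-1$ factors and $c=\dim C$. Put $M=\dim V_Y$, and let $k=\sum(n_i-1)$ over the factors of $Y$. Let $A$ and $B$ be two of these factors, of dimensions $\nu$ and $b$.

Let $P(Y,c,\rho,q)$ be the configuration of $\rho$ full pieces and $M-q-\rho$ $C$-fibres. Its excess is $\rho k-cq$. Cutting $C$ gives configurations of the same kind, with the same $q$.

Here there are too few fibres in a second direction for Lemma 3, so we use another degeneration. Consider a $B$-fibre or full piece based at $z\otimes\beta_0\otimes\gamma$, with $\beta_0\in B$ and $\gamma\in C$. A *hole at $\beta\in B$* in this piece is a set of $J$ $C$-fibres
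$$z^t\otimes\beta\otimes C\quad(1\le t\le J),\qquad z^1+\dots+z^J=z,$$
where the $z^t$ differ from $z$ only in the $A$-coordinate. Each hole creates one relation, because the sum of its fibres contains $z\otimes\beta\otimes\gamma$.

Let $e_1,\dots,e_b$ be a basis of $B$, and let $H\subseteq[\rho]\times[b]$. An *$(h,q)$-model for $H$* consists of vectors $u_i\in\mathbb C^h$ and $\gamma_i\in C$ for $i\le\rho$, and a linear map $\varphi:\mathbb C^h\otimes B\to\mathbb C^q$, such that:

- **(M1)** the $u_i\otimes e_l$ with $(i,l)\in H$ are independent and lie in $\ker\varphi$;
- **(M2)** the $\varphi(u_i\otimes e_l)\otimes\gamma_i$ with $(i,l)\notin H$ are independent.

**Lemma 10.** Suppose an $(h,q)$-model for $H$ exists, with $q\le Jb$ and $J(h+2)\le\nu$. Then one can place $\rho$ $B$-fibres and $M-q$ $C$-fibres so that:

- the $i$th $B$-fibre has a hole at $e_l$ for each $(i,l)\in H$;
- the $C$-fibres are independent;
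- the rank equals the load minus $|H|$.

*Proof.* Put $E=\mathbb C^h\oplus\mathbb C^2$, and let $W$ be the span of the vectors in (M1). Replace $\varphi$ by a general map $E\otimes B\to\mathbb C^q$ that vanishes on $W$. This preserves (M2). Split it into components $\varphi_t:E\otimes B\to\mathbb C^{q_t}$ for $t\le J$, with $q_t\le b$.

The projection from $W$ of the Segre variety $\mathbb PE\times\mathbb PB$ is irreducible and nondegenerate. It contains $\mathbb P^1\times\mathbb PB$, so its dimension is at least $b\ge q_t$. A general linear subspace of codimension at most the dimension of such a variety is spanned by its points on the variety [H, Prop. 18.10]. A dimension count allows these points to be taken in any dense open subset. Hence $\ker\varphi_t$ has codimension $q_t$, and it has a basis of pure tensors that includes the vectors in (M1).

Choose embeddings $\iota_1,\dots,\iota_J:E\to A$ with independent images, and a pure tensor $v$ in the factors other than $A,B,C$. Define $\pi:V_Y\to\mathbb C^q$ to be $\varphi_t$ on $v\otimes\iota_t(E)\otimes B$, and zero on a complement spanned by pure tensors. Then $\ker\pi$ has a basis of $M-q$ pure tensors that includes all $v\otimes\iota_t(u_i)\otimes e_l$ with $(i,l)\in H$. Place the $C$-fibres there.

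Take the $B$-fibres $z_i\otimes B\otimes\gamma_i$, where $z_i=\sum_tv\otimes\iota_t(u_i)$. Since $\pi(z_i\otimes e_l)=\varphi(u_i\otimes e_l)$, (M2) gives the stated rank. ∎

We construct models by a zero count for splines, in the style of Schoenberg and Whitney [SW].

**Lemma 11.** Let $c\le\rho\le Sc$, and suppose that each $l\in[b]$ occurs in $j$ or $j+1$ pairs of $H$. Put $\rho'=\max(c,\rho-j)$. Then $H$ has an $(h,q)$-model with
$$h=(j+2)(S+1),\qquad q=\lceil\rho'b/c\rceil .$$

*Proof.* Consider the open intervals $R_l=((l-1)\rho',l\rho')$ for $l\le b$, and $I_t=((t-1)c,tc)$ for $t\le q$. Let $t_l$ and $t_l'$ be the first and last $t$ for which $I_t$ meets $R_l$. Then $t_l'-t_l\le S$. With $\varepsilon_1,\dots,\varepsilon_q$ the standard basis of $\mathbb C^q$, define
$$u(x)=\big(x^n\exp(\xi x)\big)_{0\le n\le j+1,\ 0\le\xi\le S},\qquad \gamma(x)=(1,x,\dots,x^{c-1}),$$
$$f_l(x)=\sum_{t=t_l}^{t_l'}\exp\big((t-t_l)x\big)\,\varepsilon_t .$$
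For distinct $x_1,\dots,x_\rho$, put $u_i=u(x_i)$ and $\gamma_i=\gamma(x_i)$. There is a linear map $\varphi$ with
$$\varphi(u(x)\otimes e_l)=f_l(x)\prod_{i:(i,l)\in H}(x-x_i).$$
Condition (M1) holds by the Vandermonde determinant.

For (M2), let the $x_i$ tend to $0$ and take divided differences for each $l$. It suffices to show that the derivatives at $0$, of order less than $\rho'$, of all the functions $f_l\otimes\gamma$ are independent. A relation among them gives real polynomials $p_l$ of degree less than $\rho'$, not all zero, with
$$\sum_{l:\ t_l\le t\le t_l'}p_l^{(n)}(t-t_l)=0\qquad(t\le q,\ n<c).\tag{1}$$
If $\rho'=c$, each sum has one term, so every $p_l$ is zero. Assume therefore that $\rho'>c$. Then $t_l<t_l'$, and each sum has at most two terms.

Call $l$ and $l+1$ *linked* if $t_l'=t_{l+1}$. Take a maximal run of consecutive linked indices with $p_l\ne0$, and let $\ell$ be its length. For $l$ in the run, define $g(y)=(-1)^lp_l(y-t_l)$ on $[t_l,t_l']$. By (1), $g$ is of class $C^{c-1}$. It vanishes to order at least $c$ at every integer of its domain, including the endpoints, except possibly at the $\ell-1$ joints.

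Let the domain contain $T$ integers. The corresponding intervals $I_t$ cover the $\ell$ intervals $R_l$ up to endpoints, so $Tc\ge\ell\rho'$. The zeros just found divide the domain into $T-\ell$ gaps.

On each gap, $g^{(c)}$ is not identically zero. Integration by parts shows that it is orthogonal there to all polynomials of degree less than $c$. So it changes sign at least $c$ times on each gap, and at least $c(T-\ell)\ge\ell(\rho'-c)$ times in all.

But $g^{(c)}$ consists of $\ell$ polynomial pieces of degree at most $\rho'-c-1$. It therefore changes sign at most $\ell(\rho'-c-1)+\ell-1$ times, a contradiction. ∎

**Lemma 12.** Let $b=b_1+b_2$ and $q=q_1+q_2$, with $\rho\ge c$ and $Jb_1\ge q+\rho$. Let $Y_1$ be $Y$ with $b$ replaced by $b_1$. Suppose that:

1. $P(Y_1,c,\rho,q_1)$ is independent;
2. some $H\subseteq[\rho]\times[b_2]$, in which every $i$ occurs exactly $w\ge1$ times, has an $(h,q_2)$-model with $q_2\le Jb_2$ and $J(h+2)\le\nu$.

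Then $P(Y,c,\rho,q)$ is good.

*Proof.* Write $B=B_1\oplus B_2$. Specialize $Jw\rho$ of the $C$-fibres so that each full piece has $w$ holes, at general vectors of $B_2$. Keep everything else general, and let $W$ be the span.

Cut $B$, with all full pieces at home in $B_1$, and divide the remaining $C$-fibres so that the first part is $P(Y_1,c,\rho,q_1)$. Hypothesis 1 applies to that part, and Lemma 10 applies to the other. Hence $\dim W\ge\text{load}-w\rho$, and the fibres forming the holes are independent.

For a hole $(z^t\otimes\beta\otimes C)_t$ in the piece with $C$-coordinate $\gamma_i$, put $U=\langle z^1,\dots,z^J\rangle\otimes B\otimes\gamma_i$. Move its fibres to $z^t\otimes(\beta+\epsilon\beta^t)\otimes C$. The full piece contains $z\otimes\beta\otimes\gamma_i$, so the span now contains $\sum_tz^t\otimes\beta^t\otimes\gamma_i$. This is an arbitrary vector of $U$.

Do this for all holes and let $\epsilon\to0$. Permuting the full pieces, and the holes within each piece, acts transitively on the holes. So Lemma 2 gives
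$$\operatorname{rank}P(Y,c,\rho,q)\ge\min\Big(\text{load},\ \dim\big(W+\textstyle\sum U\big)\Big).$$

It remains to show that $W+\sum U=V$. Fix a hole in piece $i$. The space $\langle z^1,\dots,z^J\rangle\otimes B_1$ has dimension $Jb_1\ge q+\rho$. It is independent of the $Jw\rho$ base points in $V_Y$ of the fibres forming the holes, whose $B$-coordinates lie in $B_2$. Together with these and the $M-q-\rho-Jw\rho$ general base points of the other $C$-fibres, it spans $V_Y$. So $W+U\supseteq V_Y\otimes\gamma_i$. The $\gamma_i$ span $C$ because $\rho\ge c$. ∎

**Lemma 13.** For every $\epsilon>0$, the configuration $P(Y,c,\rho,q)$ is independent whenever $\nu,b,c$ are large enough, $c\le\rho\le Sc$, and $q\ge(\rho/c+\epsilon)k$.

*Proof.* Put $c_0=\max(2,\lceil2/\epsilon\rceil)$ and $h_0=\max(2Sc_0,J(2S+4))$. Cut $C$ proportionally into parts of dimension $c'\in[c_0,2c_0)$. Such a part has $\rho'\le h_0$ full pieces, and $s'=\rho'/c'$ satisfies $1\le s'\le\min(S,\rho/c+\epsilon/2)$.

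In this part, successively cut each factor other than $A,B,C$ down to dimension $1$, then $A$ down to $h_0$, and then $B$ down to $h_0$. Keep the full pieces at home in the inner block, and put no $C$-fibres there.

The inner block is independent. To see this, base its pieces at $\alpha_i\otimes\beta_i\otimes\gamma_i$, where the $\alpha_i$ and $\beta_i$ are basis vectors and the $\gamma_i$ are pairwise independent. Each space $\alpha_i\otimes\beta_i\otimes C$ is then used by at most one piece. For $i\ne j$, the space $\alpha_i\otimes\beta_j\otimes C$ receives at most the two lines given by $\gamma_i$ and $\gamma_j$.

A block split off at factor $i$, of dimension $n$ in that factor, has $\rho'$ $i$-fibres. It also has another factor of $Y$ with dimension at least $h_0$. Apply Lemmas 10 and 11 with $H=\emptyset$, with these two factors in the roles of $B$ and $A$. The block is then independent with a number of $C$-fibres that falls $\lceil s'n\rceil$ short of filling it.

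Altogether, we obtain an independent configuration with at least $M-h_0^2-s'k-d$ $C$-fibres. For large $k$ this is at least $M-q$. ∎

**Proposition 14.** Let $B$ and $A$ be the largest and second-largest factors of $Y$. If $\nu$ is large enough in terms of $d$ and $S$, then $P(Y,c,\rho,q)$ is good whenever $c\ge k$ and $k\le q\le Sk$.

*Proof.* We use induction on $b\ge\nu$, with the other dimensions of $Y$ fixed. Note that $b\le k\le db$.

*Reductions.* Cut $C$ into parts of dimension $k$ and one part of dimension in $[k,2k)$. A part of dimension $k$ with $q$ full pieces has excess zero. So the full pieces can be distributed with all excesses of the same sign, and we may assume $k\le c<2k$.

A full piece contains a $C$-fibre, so we may also assume that $\rho$ is $\lfloor cq/k\rfloor$ or $\lceil cq/k\rceil$. If $q=k$, then $\rho=c$, and we cut $C$ into slices with one full piece each. So assume $q>k$.

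Put $s=\rho/c$, $b_1=\lceil b/4\rceil$, $b_2=b-b_1\ge b/2$ and $k_1=k-b_2$. Then
$$1\le s\le S,\qquad sk<q+1,\qquad b_2\le c,\qquad q+\rho\le3Sk\le Jb_1 .$$
It remains to verify the two hypotheses of Lemma 12.

*Case 1: $b>8d\nu$.* Here $k_1\le k/2$ and $b_1\ge\nu$. Take $w=3$, and distribute the $3\rho$ pairs of $H$ cyclically over $[b_2]$. Each $l$ then occurs $j$ or $j+1$ times, where $j=\lfloor3\rho/b_2\rfloor\le J$.

We have $jb_2>3\rho-b_2\ge2c$. So Lemma 11 gives a model with $h\le(J+2)(S+1)$ and $q_2\le\max(b_2,sb_2-1)$. This is hypothesis 2.

We claim that $q_1=q-q_2\ge sk_1$. If $q_2\le sb_2-1$, this follows from $q>sk-1$. If $q_2=b_2$, then $q_1=k_1+(q-k)$, and
$$(s-1)k_1\le\frac{(s-1)k}2<\frac{q-k+1}2\le q-k .$$
By induction, $P(Y_1,c,\rho,\min(q_1,Sk_1))$ is good. Its excess is at most zero, so it is independent. Deleting $C$-fibres gives hypothesis 1.

*Case 2: $b\le8d\nu$.* Here $c<2k\le18d\nu$. Put $L=36SdJ$ and $w=\lfloor b_2/L\rfloor$. Write $C=C_1\oplus\dots\oplus C_L$ with nearly equal dimensions $c_g$. Divide $[\rho]$ proportionally into groups of sizes $\rho_g$. Choose disjoint sets $E_1,\dots,E_L\subseteq[b_2]$ of size $w$. Let $H$ consist of the pairs $(i,l)$ with $i$ in group $g$ and $l\in E_g$, for some $g$.

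For each group, Lemma 11 gives a model without holes on the indices $[b_2]\setminus E_g$, with $\gamma_i\in C_g$. Give each group its own copy of $\mathbb C^{2(S+1)}$, and let $\varphi$ vanish on this copy for $l\in E_g$. Map all groups to the same $\mathbb C^{q_2}$. Condition (M2) holds because the $C_g$ are independent.

To obtain (M1), append $\max_g\rho_g$ further coordinates, ignored by $\varphi$, that make the $u_i$ within each group independent. The resulting model has
$$h\le2L(S+1)+S\Big(\frac{18d\nu}L+1\Big),\qquad q_2=\max_g\Big\lceil\frac{\rho_g}{c_g}(b_2-w)\Big\rceil\le s(b_2-w)+2L+1 .$$
We have $q_2\le Sb_2$, and $J(h+2)\le\nu$ for large $\nu$. This is hypothesis 2.

Finally, $w\ge k/(2dL)-1$. So for large $\nu$,
$$q_1=q-q_2\ge sk_1+w-2L-2\ge\Big(s+\frac1{4dL}\Big)k_1 .$$
Lemma 13 now gives hypothesis 1. ∎

## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Use the notation of the introduction, with $c=n_d$ and $q=M-r$. Four cases are elementary.

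- If $q\le0$, the $C$-fibres inside the full pieces already span $V$.
- If $r\le c$ and $q\ge k$, cut $C$ into slices, each home to at most one full piece. Every slice is independent.
- If $r\ge c$ and $q\le k$, cut $C$ into slices, each home to at least one full piece. In each slice, one such piece and $r-1$ points already span.
- If $r<c$ and $0<q<k$, then $\sigma_r$ lies in the variety of $M\times c$ matrices of rank at most $r$. That variety has dimension $r(c+q)<\min(rm,N)$, so $\sigma_r$ is defective.

The last case is exactly the range $M-k<r<\min(c,M)$.

The remaining case is $r>c$ and $q>k$. It forces $c<M-k$, and we show that such a format has no defective $\sigma_r$. By Proposition 9, we may assume $N<K_dm^2$. Since $m\le dc$ and $M\ge n_{d-2}k/d$, we get
$$c>\frac{M}{K_dd^2}\ge\frac{n_{d-2}\,k}{K_dd^3}\ge k$$
for large $n_{d-2}$. In particular, $m\le2c$.

It suffices to treat $r=\lfloor N/m\rfloor$ and $r=\lceil N/m\rceil$. By the elementary cases, we may assume $q>k$. We have $r\le(2K_d+1)c$ and $|rk-cq|=|rm-N|<2c$. Hence $q\le(2K_d+3)k$.

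The configuration of $r$ full pieces is $P(Y,c,r,q)$, with $Y=(n_1,\dots,n_{d-1})$. By Proposition 14 with $S=2K_d+3$, it is good once $n_{d-2}$ is large enough in terms of $d$. ∎

*Proof of Corollary C.* Under either hypothesis no $\sigma_r$ is defective, which gives part 1.

If $rm\le N$, some maximal minor of the Terracini matrix is a nonzero polynomial in the coordinates of the rank-one terms. It is therefore nonzero at almost every real point. If $rm>N$, the matrix always has a kernel, and the condition number is infinite. This gives part 2.

For part 3 we use [MM, Theorem 1.5]. It states that an irreducible nondegenerate variety of dimension $m-1$ in $\mathbb P^{N-1}$ is $r$-identifiable if its Gauss map is nondegenerate, $(r+1)m\le N$, and it is not $(r+1)$-defective. The Segre variety is smooth and not linear, so its Gauss map is nondegenerate. ∎
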